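# Superexponential growth of the vorticity gradient for smooth Euler flows on the whole plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the Euler equation on $\mathbb R^2$, with finite energy and integrable vorticity, such that $\sup_{t\le T}\|\nabla\omega(t)\|_\infty\ge \exp(T^\beta)$ for every $\beta<8/7$ and all large $T$. Growth at this rate along a sequence of times is generic. Even exponential growth was previously unknown in this class.

## 1. Introduction

Consider the Euler equation
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \nabla^\perp=(\partial_2,-\partial_1).$$
For integrable Lipschitz vorticity, $\|\nabla\omega(t)\|_\infty$ grows at most double exponentially. This rate is attained at a boundary: see Kiselev–Šverák [KS] for the disc, Xu [X] for symmetric domains, and Zlatoš [Z2] for the half-plane.

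Much less is known without a boundary.

- On $\mathbb T^2$, Denisov [D] proved superlinear growth for smooth solutions. Zlatoš [Z1] proved exponential growth of the gradient for $C^{1,\alpha}$ vorticity, and of the Hessian for smooth vorticity.
- On $\mathbb R^2$, Choi–Jeong [CJ] proved linear growth and Jeong–Yao–Zhou [JYZ] superlinear growth, for smooth compactly supported vorticity.
- The best rate for smooth solutions on $\mathbb R^2$ with finite energy and integrable vorticity is due to Chen–Zhang [CZ]. They obtain any prescribed rate $e^{o(t)}$ along a sequence, and $e^{t/\log_*t}$ at all large times. Their double exponential example has non-integrable vorticity, infinite energy, and unbounded initial velocity and strain.
- Alazard–Said [AS] proved generic unbounded growth of Sobolev norms, without a rate.

We show that no exponential bound holds in the plane. Let $\mathcal X$ be the Fréchet space of divergence-free $u\in L^2(\mathbb R^2)$ with $\operatorname{curl}u\in W^{k,1}$ for every $k$. Its elements belong to every $H^m$.

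**Theorem 1.**

(a) For a dense set of $u_0\in\mathcal X$, the solution satisfies, for every $\beta<8/7$,
$$\sup_{0\le t\le T}\|\nabla\omega(t)\|_\infty\ge \exp(T^\beta)\qquad\text{for all sufficiently large }T .$$

(b) For a residual set of $u_0\in \mathcal X$,
$$\limsup_{t\to\infty}\,t^{-\beta}\log\|\nabla\omega(t)\|_\infty=\infty\qquad\text{for every }\beta<8/7 .$$
The same holds in the space of divergence-free $H^m$ fields, for each $m\ge4$.

Since $\|\nabla\omega(t)\|_\infty\le\|\nabla\omega_0\|_\infty\exp\int_0^t\|\nabla u\|_\infty$, the velocity gradient of these solutions is also unbounded: in (a), $\sup_{t\le T}\|\nabla u(t)\|_\infty\ge T^{1/7-o(1)}$.

Theorem 1 does not reach the double exponential bound. As in [CZ], the vorticities we construct are not compactly supported. The bound in (a) concerns the running maximum, not each individual time.

The main work is a finite-time statement. For small $\varepsilon>0$ put
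$$L=\log\frac1\varepsilon,\qquad a=L^{-10},\qquad N=\varepsilon^{-8/3}L^{-10},\qquad M=aN^2L^{-2}.$$

**Theorem 2.** For every small $\varepsilon$ there is $\omega_0\in C_c^\infty(\mathbb R^2)$, with zero integral and support in a fixed disc, such that
$$\sup_{0\le t\le N}\|\nabla\omega(t)\|_\infty>e^M .$$
As $\varepsilon\to0$, these data satisfy $\|\omega_0\|_\infty=O(\varepsilon^{-2})$ and $\|\nabla^k\omega_0\|_{L^1}=O_k(\varepsilon^{-k})$ for all $k\ge0$.

### The two new ideas

*The fluid builds its own wall.* A travelling vortex pair carries an oval of fluid with it. We fill the upper half of the oval with constant vorticity $a$, and the lower half with $-a$. A second pair, far ahead, makes the oval shrink slowly, so that it sheds fluid without taking any in. The transition layer along the axis is then drained exponentially fast. At the front of the oval a right-angled corner forms on about $t$ dyadic scales, and it produces a strain of order $at$. The total compression by time $N$ is $\exp(-caN^2)$.

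*Topology replaces stability.* The compression acts along the axis, where an odd vorticity vanishes. To produce a gradient we must break the symmetry, and no adequate stability estimate is available. Instead, we use Borsuk's theorem to find a nonzero even perturbation that stays negligible up to time $N$.

We borrow the expansion of the velocity from [KS], an energy argument from Yan–Yao [YY], symmetrization of the Biot–Savart kernel as in [ISG], and the assembly of distant solutions from [BL, CZ]. For related confinement results see [Me]. Eroding dipoles appear, in three dimensions, in [CGV].

## 2. Preliminaries

### 2.1. The half-plane kernel

Let $\mathbb H=\{x_2>0\}$, $\bar x=(x_1,-x_2)$, and
$$G(x,y)=\frac1{2\pi}\log\frac{|x-\bar y|}{|x-y|},\qquad Gf(x)=\int G(x,y)f(y)\,dy .$$
For $x,y\in\mathbb H$,
$$|\nabla_yG|=\frac{x_2}{\pi|x-y||x-\bar y|},\qquad \partial_{x_1}G=-\partial_{y_1}G,\qquad \int f\,\partial_1Gg=-\int g\,\partial_1Gf. \tag{1}$$
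We identify $p\in\mathbb R$ with $(p,0)$. For bounded $f$ with bounded support in $\mathbb H$, define
$$S_f(p,\ell)=-\frac2\pi\int_{y\in\mathbb H,\ |y|>\ell}\frac{y_1y_2}{|y|^4}f(p+y)\,dy .$$

**Lemma 3.** For $|y|\le\ell$,
$$\nabla^\perp Gf(p+y)-\nabla^\perp Gf(p)=S_f(p,\ell)(-y_1,y_2)+O(\ell\|f\|_\infty).$$
Moreover $|S_f(p,1)|\le\|f\|_1$, and for $|p-p'|\le\ell$,
$$|S_f(p,\ell)-S_f(p',\ell')|\le C\|f\|_\infty\big(1+|\log(\ell/\ell')|\big).$$

*Proof.* The part of $f$ in $B(p,2\ell)$ induces a velocity $O(\ell\|f\|_\infty)$. The velocity induced by the rest has second derivatives $O(\|f\|_\infty/\ell)$ in $B(p,\ell)$, and its gradient at $p$ is $S_f(p,2\ell)\operatorname{diag}(-1,1)$. The bounds on $S_f$ hold because its kernel is $O(|y|^{-2})$ with gradient $O(|y|^{-3})$. ∎

### 2.2. Energy controls the shape of a vortex

Fix a smooth, radial, nonincreasing $W\ge0$ of mass $4\pi$, supported in the unit disc. Let $E_0(f)=-\frac1{4\pi}\iint\log|x-y|f(x)f(y)$.

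**Lemma 4** (after [YY]). Let $f$ be a compactly supported rearrangement of $W$, with $\mathcal D=E_0(W)-E_0(f)\ge0$ sufficiently small. There is a disc of radius $3$ outside which $f$ has mass at most $C\mathcal D$. If $z$ is the centre of mass of $f$ restricted to this disc, then $\|f-W(\cdot-z)\|_1\le C\sqrt{\mathcal D}$.

*Proof.* If $k$ is Lipschitz and eventually constant, then $\log r-ck(r)$ is increasing for small $c>0$. Riesz's rearrangement inequality gives
$$\iint k(|x-y|)\big(f(x)f(y)-W(x)W(y)\big)\le C_k\mathcal D .$$
Taking $k=\min((r-2)_+,1)$ yields $\iint_{|x-y|>3}f(x)f(y)\le C\mathcal D$, and hence the disc.

Translate so that $z=0$, and take $k=\min(r^2,36)$. Restricting the integral of $f(x)f(y)$ to the disc and expanding the square gives $\int k(|y|)(f-W)\le C\mathcal D$.

Let $\{W>h\}$ be the disc of radius $r_h$, and let $P_h=\{W>h\}\setminus\{f>h\}$. By the layer-cake formula,
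$$\int k(|y|)(f-W)\ge\int dh\int_{P_h}(r_h^2-|y|^2)\,dy\ge\frac1{2\pi}\int|P_h|^2dh\ge c\|f-W\|_1^2 .\qquad∎$$

### 2.3. The point-vortex pair

Vortices of strengths $\pm4\pi$ at $\pm e_2$ travel with velocity $e_1$. In the moving frame, the stream function is
$$\Psi_0(x)=\log\frac{|x+e_2|^2}{|x-e_2|^2}-x_2 .$$
With $z=x_1+ix_2$ and $u^0=\nabla^\perp\Psi_0$, direct computation gives
$$u^0_1-iu^0_2=\frac4{1+z^2}-1,\qquad u^0_2=\frac{8x_1x_2}{|1+z^2|^2},$$
$$x\cdot\nabla\Psi_0=-x_2\Big(1+\frac{4(|x|^2-1)}{|1+z^2|^2}\Big). \tag{2}$$
On the axis, $u_1^0=U(x_1):=(3-x_1^2)/(1+x_1^2)$. For $|x_1|\ge1$ and $x_2>0$ we have $u_1^0<U(x_1)$.

The only critical points of $\Psi_0$ are the nondegenerate saddles $F=(\sqrt3,0)$ and $R=-F$, with eigenvalues $\pm\sqrt3/2$. In $\mathbb H$, $\Psi_0>0$ exactly when $|x|^2+1<2x_2\coth(x_2/2)$. This region contains the half-disc of radius $\sqrt3$ and lies in $(-\sqrt3,\sqrt3)\times(0,3)$. It is bounded by a segment of the axis, traversed from $R$ to $F$, and by an *arc*, traversed from $F$ to $R$.

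We write $Q=[-4,4]\times[0,4]$ and $Q'=Q\setminus B(e_2,1/4)$.

## 3. The initial data

We fix small constants $r_1,b,c_1$, in this order, then a large constant $D_0$, and finally let $\varepsilon\to0$. The symbol $o(1)$ denotes a quantity made arbitrarily small, uniformly on $[0,N]$, by taking $D_0$ large and then $\varepsilon$ small. Constants are independent of $\varepsilon$. They are independent of $D_0$ unless they multiply a factor that vanishes with $\varepsilon$.

Set
$$\sigma(t)=(D_0^2+t)^{-3/2},\qquad \sigma_0=\sigma(0),\qquad \tau=(\log\sigma)^2,\qquad \eta=e^{-4M}.$$
On $[0,N]$,
$$\varepsilon^4L^3\le a\sigma,\qquad \tau\le16L^2,\qquad \int_0^\infty\sigma=2/D_0. \tag{3}$$

Let $n=\lceil e^{20M}\rceil$. The data depend on a parameter $s\in\mathbb R^n$ with $1\le|s|\le2$.

**The cores.** For $j=1,2$, let $\omega^j_0=\varepsilon^{-2}W((x-Z^j_0)/\varepsilon)$, where
$$Z_0^1=(0,1),\qquad Z_0^2=\Big(D_0,\ \big(1+\tfrac{6|s|-5}{D_0}\big)^{-1}\Big).$$

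**The weak patch.** Let $C_*$ be a large absolute constant, specified after (5). For large $D_0$, the set
$$\{x\in Q:\ \Psi_0+C_*\sigma_0x_2\ge c_1\sigma_0/2\}$$
is a compact subset of $\{|x_1|<\sqrt3,\ 0<x_2<3,\ \Psi_0>-5C_*\sigma_0\}$. Indeed, a point of it with $|x_1|\ge\sqrt3$ would have $x_2\ge c_1/(2C_*)$, and hence $\Psi_0\le-c$.

Choose a smooth $0\le\chi_0\le1$, independent of $\varepsilon$, equal to $1$ on the first set and compactly supported in the second. Fix $r_0<b/10$ such that $\chi_0=0$ on $B(F,4r_0)$.

**The seed.** Take $g\in C_c^\infty(0,1)$ with $\int g=0$ and $\max|g|=1$. Take an even cutoff $0\le h\le1$ in $C_c^\infty(-2r_0,2r_0)$, equal to $1$ on $[-r_0,r_0]$. Put
$$\beta_s(x)=n^{-L}h(x_2)\sum_{i=0}^{n-1}s_i\,g\big(n(x_1-\sqrt3)/r_0-i\big).$$

Let $\omega^s$ be the solution whose initial value is $\beta_s$ plus the odd extension in $x_2$ of $\omega_0^1+\omega_0^2+a\chi_0$. These data have the size and support required in Theorem 2. By uniqueness,
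$$\omega^{-s}(t,x)=-\omega^s(t,\bar x). \tag{4}$$
Call $s$ **balanced** if $|\omega^s(t,x)+\omega^s(t,\bar x)|\le\eta$ for all $x$ and all $t\le N$.

**Notation.** Let $\omega^1,\omega^2,\vartheta$ be the transports, by the flow of $\omega^s$, of $\omega_0^1$, $\omega_0^2$ and $a\chi_0\mathbf 1_{\{a\chi_0>\eta\}}$. A particle is *saturated* if it carries $\vartheta=a$.

Let $Z^j$ be the centre of mass of $\omega^j$, and define
$$d_j=Z^j_2,\qquad D=Z^2_1-Z^1_1,\qquad \bar\omega^j=\varepsilon^{-2}W((x-Z^j)/\varepsilon),$$
$$\phi=G\vartheta,\qquad \psi=G\bar\omega^1+G\bar\omega^2+\phi,$$
$$V_j=\partial_2\psi(Z^j),\qquad \nu=D(V_2-V_1),\qquad \Psi=\psi-V_1x_2,\qquad \zeta=\Psi/\sigma .$$
The function $\nu$ is continuous in $(t,s)$, and $\nu(0)=6|s|-5+o(1)$.

Unless stated otherwise, we use the moving frame in which $Z^1=(0,d_1)$. Particles then have velocity $v=u-\dot Z^1_1e_1$. The symbol $\dot Z^j$ always denotes the velocity in the fixed frame. Outside the supports of the $\bar\omega^j$,
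$$\Psi=\Psi_0(x/d_1)+\big[G\bar\omega^2-x_2\partial_2G\bar\omega^2(Z^1)\big]+\big[\phi-x_2\partial_2\phi(Z^1)\big]. \tag{5}$$
At $t=0$ the two brackets are $O(D_0^{-3}x_2)$ and $O(ax_2)$ on $Q$. We choose $C_*$ so that their sum is at most $C_*\sigma_0x_2$ in absolute value. Consequently, at $t=0$,
$$\zeta<c_1/2\ \text{ at unsaturated points of }Q,\qquad \zeta\ge-9C_*\ \text{ on }\operatorname{supp}\vartheta. \tag{6}$$

If $s$ is balanced, particles with $|\omega^s|\ge\eta$ never touch the axis. In particular, $\vartheta$ stays supported in $\mathbb H$. While the cores stay in $\mathbb H$, the vorticity $\omega^s$ differs from the odd extension of $\omega^1+\omega^2+\vartheta$ by at most $2\eta$, on a set of bounded measure. Thus
$$u=\nabla^\perp G(\omega^1+\omega^2+\vartheta)+u^{\rm err},\qquad \operatorname{div}u^{\rm err}=0,\qquad |u^{\rm err}|\le C\eta. \tag{7}$$

## 4. The oval erodes

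Let $\mathcal D=\sum_j\big(E_0(\bar\omega^j)-E_0(\omega^j)\big)$.

**Proposition 5.** Suppose that $s$ is balanced and $2\le\nu\le6$ on $[0,T]$, where $T\le N$. Then the following hold on $[0,T]$.

- **(H1)** $|d_j-1|\le D_0^{-1/2}$ and $\frac12\le D^2/(D_0^2+t)\le14$.
- **(H2)** $\mathcal D\le\varepsilon^4L^2$ and $\operatorname{supp}\omega^j\subset B(Z^j,r_1)$.
- **(H3)** Unsaturated points of $Q$ have $\zeta\le1$. Each point of $\operatorname{supp}\vartheta$ lies either in the *wake* $\{x_1<-4\}$ or in $Q\cap\{x_1\le3,\ \zeta\ge-\tau^2\}$.

Moreover,
$$\dot\nu=\big(\nu^2-16+o(1)\big)D^{-2}. \tag{8}$$

*Proof.* We use a continuity argument: we assume (H1)–(H3), which hold initially, and strictly improve them.

### Step 1. The cores act as point vortices

Let $\xi^j=\omega^j-\bar\omega^j$ and $q=\varepsilon^4+\sum_j\int|x-Z^j|^2|\xi^j|$. Apply Lemma 4 after rescaling. The centre it provides is within $C\mathcal D$ of $Z^j$. Hence $\|\xi^j\|_1\le C\sqrt{\mathcal D}$, and $\omega^j$ has mass at most $C\mathcal D$ outside $B(Z^j,7\varepsilon)$. Therefore
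$$q\le C(\varepsilon^4+\varepsilon^2\sqrt{\mathcal D}+r_1^2\mathcal D)\le C\varepsilon^4L^2\le a\sigma, \tag{9}$$
with $C$ independent of $r_1$.

Each $\xi^j$ has zero mass and zero first moments, so $|\int f\xi^j|\le q\sup_{B(Z^j,r_1)}|\nabla^2f|$. Set $w=u-\nabla^\perp\psi$. By (7),
$$|w(x)|\le Cq\langle x\rangle^{-2}+C\eta\qquad\text{on }\{x_1\le4,\ x_2\ge0\}\setminus B(e_2,1/4). \tag{10}$$
On this set $v=u^0+o(1)$. By (5) and Lemma 3, on $Q'$ we also have
$$\Psi=\Psi_0+o(1)x_2,\qquad\text{and}\qquad v_2=u_2^0+o(1)x_2\ \text{ if }x_2\ge\varepsilon^{10}. \tag{11}$$

It follows that $A=\{x\in Q:\Psi>0\}$ lies in $(-2,2)\times(0,3)$, and $\Psi=0$ on $\partial A$. Since $\Psi$ is superharmonic, $\Psi\ge c$ on $B(e_2,1/2)$. By (H3), this disc is saturated.

Thus $\vartheta$ is constant on each $B(Z^j,1/4)$. There $\nabla^\perp\psi-K*\bar\omega^j$ is harmonic and bounded. Since $\int\omega^j\,K*\omega^j=0$, we get
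$$\dot Z^j=\nabla^\perp\psi(Z^j)+w^j,\qquad |w^j|\le Cq,\qquad |w^2_2|\le C\sigma q. \tag{12}$$
For the last bound, a core receives no net vertical velocity from its own image, by (1). All other vorticity is at distance at least $D/2$ from $Z^2$, where the third derivatives of $G$ are $O(D^{-3})$.

### Step 2. The patch is almost steady

Write $\vartheta=a\mathbf 1_A+\rho$, and put $\delta=\tau^2\sigma$ and $\mu=aL^5=L^{-5}$. By (H3), the part of $\rho$ in $Q$ is supported in $\Sigma=Q'\cap\{|\Psi|\le\delta\}$. We claim that
$$|\Sigma|+\sup_x\int_\Sigma\frac{|\nabla\Psi(y)|}{|x-y|}\,dy\le C\delta L. \tag{13}$$

Mollify $\phi$ at scale $\varepsilon^{10}$. This produces $\tilde\Psi$ with $\|\tilde\Psi-\Psi\|_{C^1}\le\varepsilon^{10}$ and $\|\tilde\Psi-\Psi_0\|_{C^2}=o(1)+O(aL)$ near $Q'$. The critical points of $\Psi_0$ are nondegenerate. We can therefore cover $Q'$ by finitely many fixed discs, each with two independent directions $e$ for which either $\partial_e\tilde\Psi$ or $\partial_e^2\tilde\Psi$ never vanishes on the disc.

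On a chord in such a direction, $\tilde\Psi$ has at most two monotone pieces. The integral of $|\partial_e\tilde\Psi|$ over the part of the chord where $|\tilde\Psi|\le2\delta$ is thus at most $8\delta$. Hence $\int_{\Sigma\cap B(x,\ell)}|\nabla\tilde\Psi|\le C\delta\ell$. Summing over dyadic $\ell\ge\delta$ gives the integral bound in (13), for $\tilde\Psi$ and so for $\Psi$. The area bound follows from it, because $|\nabla\tilde\Psi|$ is comparable to the distance to the two critical points of $\tilde\Psi$.

Next consider the wake. In $\{x_1\le-3\}$ we have $-2\le v_1\le-1/2$. A particle of the patch that is at a point $y$ of the wake at time $t$ has spent at least time $1/2$ in $\Sigma\cap\{x_1\le-3\}$. Each time $t'$ of this visit satisfies $|y|\ge c(1+t-t')$. By (13) and (3),
$$\int|\rho|\langle y\rangle^{-2}dy\le C\mu\Big(\sigma(t)+\int_0^t\frac{\sigma(t')\,dt'}{(1+t-t')^2}\Big)\le C\mu\sigma(t). \tag{14}$$

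We now show that
$$|\partial_t\phi|\le C\mu\sigma\qquad\text{on }\ \Sigma\ \cup\ (Q\cap\{x_1\ge-3\})\ \cup\ B(Z^2,1/4). \tag{15}$$
Write $v=\nabla^\perp\Psi+\tilde w$, so that $|\tilde w|\le Cq$ on $Q'$. Let $\chi\in C_c^\infty(B(e_2,1/2))$ equal $1$ on $B(e_2,1/4)$. Both $v$ and $\mathbf 1_A\nabla^\perp\Psi$ are divergence free. The transport equation therefore gives
$$\partial_t\phi(x)=\int\nabla_yG\cdot v\,\rho\,dy+a\int_A\nabla_y\big((1-\chi)G\big)\cdot\tilde w\,dy .$$
The second term is $O(aq)$. In the first, the integral over $Q$ is $O(a\delta L+aq)$, by (13). The part of the wake with $|x-y|\ge1$ is controlled by (1) and (14). The remaining part of the wake occurs only if $x\in\Sigma$ and $x_1<-3$. Then $x_2\le C\delta$, and (1) bounds its contribution by $Cax_2\log(1/x_2)\le Ca\delta L$. This proves (15).

By (1) and (14), also $|\partial_1\phi|\le C\mu\sigma$ on $B(Z^2,1/4)$. Interior estimates for harmonic functions now give
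$$|\partial_t\nabla\phi|\le C\mu\sigma\ \text{ on }B(Z^j,\tfrac18),\qquad |\partial_1\phi|+|\nabla^2\phi|\le C\mu\sigma\ \text{ on }B(Z^2,\tfrac18). \tag{16}$$

### Step 3. Motion of the centres

We have $\int_A\partial_1\Psi=0$ and $\int_A\partial_1G\mathbf 1_A=0$. By the mean value property and (1),
$$4\pi\,\partial_1G\mathbf 1_A(Z^1)=-\int_A\partial_1G\bar\omega^1=\int_A\partial_1G(\bar\omega^2+\rho)=O(\sigma).$$
Together with (14), this gives $\partial_1\phi(Z^1)=O(\mu\sigma)$. By (12), (16) and the explicit field of a vortex pair,
$$\dot d_1=-(8+o(1))D^{-3},\qquad \dot d_2=(8+o(1))D^{-3},\qquad \dot D=\nu/D+O(q). \tag{17}$$

Moreover,
$$V_j=1/d_j+\partial_2G\bar\omega^{3-j}(Z^j)+\partial_2\phi(Z^j).$$
The time derivatives of the last two terms are $O(D^{-4})$ and $O(\mu\sigma)$. Hence $\dot V_j=O(\sigma)$ and $\dot V_2-\dot V_1=-(16+o(1))D^{-3}$, which proves (8).

By (17), $|d_j-1|\le C/D_0$ and $3\le(D^2)'\le13$. This improves (H1).

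### Step 4. The energy deficit

Let $E(f)=\frac12\int fGf$ and
$$\mathcal H=E(\bar\omega^1+\bar\omega^2+\vartheta)-E(\omega^1+\omega^2+\vartheta).$$
The free-space self-interactions of the cores contribute $\mathcal D$. Every other term pairs some $\xi^j$ with a function having bounded second derivatives. So $\mathcal H=\mathcal D+O(q)$, and $\mathcal H(0)=0$.

By (7), the second energy has derivative $O(\eta/\varepsilon)$. Differentiating the first in the fixed frame, we obtain
$$\dot{\mathcal H}=4\pi\sum_j\nabla\psi(Z^j)\cdot w^j+\int\vartheta\,w\cdot\nabla\psi+O(\eta/\varepsilon).$$
Apply the last identity of (1) to each of the two vorticities in $\mathcal H$, and subtract. This gives
$$4\pi\sum_jw^j_2+\int\vartheta w_2=O(\eta).$$
We may therefore replace $\psi$ by $\Psi$ in the formula for $\dot{\mathcal H}$.

Now $\nabla\Psi(Z^1)$ and $\partial_1\Psi(Z^2)$ are $O(\sigma)$, while $\partial_2\Psi(Z^2)$ is bounded and $w^2_2=O(\sigma q)$. Also $\int_Aw\cdot\nabla\Psi=0$, and the integral against $\rho$ is $O(\sigma q)$ by (10) and (14). Thus $|\dot{\mathcal H}|\le C\sigma q$.

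It follows that $\sup\mathcal D\le C\sup q$, with $C$ independent of $r_1$. If $r_1$ is small, (9) yields $\mathcal D\le C\varepsilon^4$.

### Step 5. Confinement of the cores

Work in the fixed frame, on the disc $B(Z^j,1/8)$. There
$$\Psi^j:=\psi-V_jx_2=-2\log\max(|x-Z^j|,\varepsilon)+O(1).$$
Choose a constant $H$, and then $r_2>0$, such that $\Psi^j\ge H-1$ implies $|x-Z^j|<r_1/2$, and $\Psi^j\ge H+4$ on $B(Z^j,2r_2)$.

Outside $B(Z^j,r_2)$, the function $\Psi^j$ is bounded in $C^2$. By Steps 2 and 3, it satisfies $|(\partial_t+V_j\partial_1)\Psi^j|\le C'\sigma$ there. Hence
$$Y=\Psi^j+C'\int_0^t\sigma=\Psi^j+o(1)$$
satisfies $\dot Y\ge w\cdot\nabla Y$ along particles in that region.

Take a smooth nonincreasing $f$, equal to $1$ on $(-\infty,H+2]$ and to $0$ on $[H+3,\infty)$. The weight $\Theta=\exp(20Lf(Y))$ satisfies
$$|\nabla\Theta|\le CL\Theta,\qquad |\nabla\Theta(x)-\nabla\Theta(y)|\le CL^2|x-y|\big(\Theta(x)+\Theta(y)\big).$$
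To see the second bound, treat $|x-y|\le1/L$ and $|x-y|>1/L$ separately.

Let $\omega_{\rm out}$ be the part of $\omega^j$ outside $B(Z^j,r_2)$. Its mass is $O(q)$, and $w=K*\omega_{\rm out}+O(q)$ outside $B(Z^j,2r_2)$. Symmetrizing the odd kernel $K$, we find
$$\frac d{dt}\int\Theta\omega^j\le\int\omega^j\,w\cdot\nabla\Theta\le CL^2q\int\Theta\omega^j .$$
Since $L^2N\sup q\to0$, the mass of $\omega^j$ in $\{Y\le H+2\}$ is $O(\varepsilon^{20})$.

A point with $Y\le H+1$ is at distance at least $c$ from $\{Y>H+2\}$. The inequality $\|K*f\|_\infty\le C(\|f\|_1\|f\|_\infty)^{1/2}$ then gives $|w|\le Cq+C\varepsilon^9$ at such a point. So no particle can pass from $Y=H+1$ to $Y=H$ in time $N$. Together with Step 4, this improves (H2).

### Step 6. Erosion

Differentiate (5) and use (2), (10) and (15)–(17). Along particles in $\Sigma$,
$$\dot\Psi=\frac{\dot d_1}{d_1^2}\,x_2\,m(x/d_1)+o(\sigma)x_2+O(\mu\sigma),$$
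where $m$ is the factor in parentheses in (2). If $|x|\ge3/2$, then $m(x/d_1)\ge1$. If $|x|\le3/2$, then $x_2\le C\delta$ by (11). Since $\dot\sigma/\sigma=-\frac32\sigma^{2/3}$ and $\mu\tau^2\to0$, we conclude that
$$-C\le\dot\zeta\le-c_0x_2+\tau^{-2}\qquad\text{in }\Sigma=Q'\cap\{|\zeta|\le\tau^2\}, \tag{18}$$
with an absolute $c_0>0$.

A particle in $\Sigma$ at height $b$ is close to the arc. During the preceding unit of time it was near the arc, at height at least $cb$. By (18), we can choose $c_1$, depending only on $b$, so that:

**(G)** If a particle in $Q$ is at height $b$ at a time $t\ge1$, with $|\zeta(t)|\le c_1$, then it was in $Q$ at time $t-1$, with $\zeta(t-1)\ge2c_1$.

We also need a bound on passage times.

**(P)** If a particle stays in $Q$ with $c_1/2\le|\zeta|\le\tau^2$ throughout $[t,t+\tau(t)]$, then $\zeta>0$, and it attains height $b$ in the second half of this interval.

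To prove (P), note that $\sigma$ changes by a factor $1+o(1)$ on the interval. The particle stays within $o(1)$ of $\{\Psi_0=0\}$, at height at least $c\sigma$. Consider the boxes $\{|x_1\mp\sqrt3|\le b,\ 0\le x_2\le b\}$ at $F$ and $R$. In them, (11) gives $\pm\frac d{dt}\log x_2\ge1/2$. Each visit therefore lasts $O(\log(1/\sigma))=o(\tau)$. The box at $F$ is left through its top, and the box at $R$ through a side.

Outside the boxes, $v=u^0+o(1)$, so the particle follows one of four orbits for a bounded time:

- the axis from the right of $Q$ to $F$;
- the arc from $F$ to $R$;
- the axis from $R$ to $F$;
- the axis from $R$ out of $Q$.

By (11), $\Psi>0$ near the third orbit and $\Psi<0$ near the first and fourth. So a particle with $\zeta<0$ leaves $Q$ in time $o(\tau)$, and one with $\zeta>0$ completes each circuit in time $o(\tau)$. This proves (P).

By (18), an increase of $\zeta$ by $c_1/2$ inside $\Sigma$ takes longer than $\tau$. Hence (P) and (G) forbid a passage from $\zeta=c_1/2$ to $\zeta=c_1$. Likewise, (P) forbids a passage from $-c_1$ to $-c_1/2$ inside $Q$. Using (6), (G), and $\zeta\le0$ on $\partial Q$, we obtain:

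**(E1)** Unsaturated particles in $Q$ have $\zeta\le c_1$.

**(E2)** An unsaturated particle in $Q$ at height $b$, at a time $t\ge1$, has $\zeta\le-c_1$. Until it leaves $Q$, it then has $\zeta\le-c_1/2$, and so $x_2\ge c\sigma>\varepsilon^9$.

Similarly, (6), (P) and the lower bound in (18) show that $\zeta\ge-C\tau>-\tau^2/2$ on $Q\cap\operatorname{supp}\vartheta$. In particular, the patch cannot reach the top of $Q$. It cannot return from the wake. Since $v_1<0$ on $x_1=\sqrt3+b/2$, we also have
$$\operatorname{supp}\vartheta\subset\{x_1<\sqrt3+b/2\}. \tag{19}$$
This improves (H3) and completes the proof. ∎

## 5. The corner

In this section $s$ is balanced and $2\le\nu\le6$ on all of $[0,N]$.

Let $p(t)$ be the trajectory of $v-u^{\rm err}$ with $p(0)=\sqrt3$. It stays on the axis. Since $\sqrt3$ is an attracting zero of $U$, we have $p=\sqrt3+o(1)$. Write $y=x-p(t)$.

Near the axis in $Q$, the velocity induced by the cores is $u^0+e_1+o(1)$ in $C^2$. By Lemma 3, particles with $|y|\le\ell$, where $e^{-2M}\le\ell\le2b$, obey
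$$\dot y=S(t,\ell)(-y_1,y_2)+O\big((a+\ell)\ell\big),\qquad S(t,\ell)=\tfrac{\sqrt3}2+o(1)+S_\vartheta(p,\ell). \tag{20}$$
The implied constant is independent of $b$.

For a small absolute constant $c_2\in(0,1)$, fixed below, let
$$\underline S(t,\ell)=\tfrac12+c_2a\min\big(\log(1/\ell),t\big).$$
Define $r(t)$ by $r(0)=r_0$ and $\dot r=-\frac14\underline S(t,r)\,r$ until $r=e^{-2M}$. After that, keep $r$ constant. On $[0,N]$,
$$t/8\le\log(1/r)\le\log(1/r_0)+t+at^2. \tag{21}$$
Thus $-\dot r/r\ge cat$ until $r$ stops. Since $M=aN^2/L^2$, it stops before time $N/2$.

**Proposition 6.** For $t\le N$ and $r(t)\le\ell\le2b$, we have $S(t,\ell)\ge\underline S(t,\ell)$.

*Proof.* Put
$$\gamma(h)=\frac h{\sqrt{\log(1/h)}},\qquad J=x_2|y_1|^3e^{t/10}.$$
We use a continuity argument with two hypotheses, both true initially.

- **(C1)** $\vartheta=0$ where $0\le y_2\le b/2$ and $y_1\ge2\gamma(y_2)+2r$.
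- **(C2)** $\vartheta=a$ where $-2+\varepsilon^{10}\le x_1\le p$, $\ x_2\le\min(|y_1|/2,\varepsilon^{10})$, and $J\ge3$.

### Step 1. The hypotheses imply the strain bound

Let $\ell\ge r$. Only $\{y_1>0\}$ contributes negatively to $S_\vartheta(p,\ell)$. By (C1), the size of this contribution is at most
$$Ca+Ca\int_r^{b}\frac{(\gamma(h)+r)^2}{h^3}\,dh\le Ca\big(1+\log\log(1/r)\big)\le CaL .$$
By (C2), the sector $\{y_1<0,\ |y_1|/4\le y_2\le|y_1|/2\}$ is saturated for $3e^{-t/40}\le|y|\le\varepsilon^{10}$. Integrating over it gives an absolute $c_2$ such that
$$S_\vartheta(p,\ell)\ge c_2a\min\big(\log(1/\ell),t\big)-CaL,\qquad r\le\ell\le5. \tag{22}$$
Since $aL\to0$, this implies the asserted bound. It remains to improve (C1) and (C2).

### Step 2. The fluid ahead of the corner stays clean

Consider a particle on the curve $y_1=\gamma(y_2)+r$, with $0\le y_1,y_2\le b$, and put $\ell=|y|$. Then $y_1\ge c\ell/\sqrt{\log(1/\ell)}$, and
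$$-\dot r\le\tfrac14\underline S(t,\ell)r+ar\log(\ell/r)\le\tfrac14\underline S(t,\ell)y_1+a\ell .$$
Since $0\le\gamma'\le1$, (20) gives
$$\frac d{dt}\big(y_1-\gamma(y_2)-r\big)\le-\tfrac34\underline S(t,\ell)y_1+C(a+\ell)\ell .$$
This is negative. Indeed, $\ell\sqrt{\log(1/\ell)}$ is small when $b$ is small. Also $a\sqrt{\log(1/\ell)}\le C\sqrt a\,\underline S(t,\ell)$: this is immediate if $\log(1/\ell)\le t$, and follows from (21) otherwise.

Initially the patch lies in $\{y_1<0\}$. It cannot enter $\{0\le y_2\le b,\ y_1\ge\gamma(y_2)+r\}$ through the curve. It cannot enter through the top, because (19) gives $y_1<b$, and $v_2>0$ there. It never touches the axis. So it avoids this set, which improves (C1).

### Step 3. The layer along the axis is drained

Let
$$\mathcal T=\{-2\le x_1\le p,\ \ 0\le x_2\le\min(|y_1|,b)\}.$$
We claim that $\dot J<0$ for particles in $\mathcal T$ with $1\le J\le2$ and $x_1\ge-2+\varepsilon^9$. At these points $|y_1|\ge x_2\ge ce^{-N/10}$, so $u^{\rm err}$ is negligible.

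The contribution of the cores to $\frac d{dt}\log(x_2|y_1|^3)$ is
$$\frac{8x_1}{(1+x_1^2)^2}-\frac{3(\sqrt3+x_1)}{1+x_1^2}+O(b)+o(1).$$
The explicit expression is at most $-1/4$ on $[-2,\sqrt3]$. For $x_1\ge0$, use $8x_1/(1+x_1^2)\le4$. For $x_1\le0$, use $1+x_1^2\le5$.

By Lemma 3, the contribution of the patch is
$$S_\vartheta(x_1,x_2)-3S_\vartheta(p,|y|)+O(a),$$
where the first term is centred at $(x_1,0)$ and has radius $x_2$. Put $\ell=\varepsilon^{10}|y_1|/4$. Lemma 3 gives
$$S_\vartheta\big(x_1,\max(\ell,x_2)\big)=S_\vartheta(p,|y|)+O(aL).$$

Suppose $x_2<\ell$. By (C2), the half-disc of radius $\ell$ about $(x_1,0)$ is saturated above height $4x_2$. A constant contributes nothing to $S_\vartheta$ on a half-annulus. The strip of height $4x_2$ contributes at most
$$Ca\int_{|z|>x_2,\ 0<z_2<4x_2}z_2|z|^{-3}\,dz\le Ca .$$
So in all cases $S_\vartheta(x_1,x_2)=S_\vartheta(p,|y|)+O(aL)$.

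Since $J\ge1$, we have $|y|\ge e^{-t/40}\ge r$. By (22), the patch contributes $-2S_\vartheta(p,|y|)+O(aL)\le CaL$. As $1/10<1/4$, the claim follows.

Particles cross the remaining strip $-2\le x_1\le-2+\varepsilon^9$ once, leftwards, in time $O(\varepsilon^9)$. There $\frac d{dt}\log J\le CN$ whenever $J\ge1$, by Lemma 3. Hence **no particle can pass from $J=1$ to $J=2$ while staying in $\mathcal T$.**

Take an unsaturated particle in $\mathcal T$ with $J\ge2$. For small $b$, we have $J<1$ on all of $\mathcal T$ when $t\le1$. So this particle last entered $\mathcal T$ after time $1$, at a point with $J>1$.

The entry was not through the axis, where $J=0$. It was not through the left side, where $v_1<0$. Nor was it through the diagonal $y_2=-y_1$: there $|y|\ge r$, and (20) gives $\dot y_1+\dot y_2>0$. Thus the particle entered at height $b$. By (E2), its present height exceeds $\varepsilon^9$.

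Therefore $\mathcal T\cap\{J\ge2,\ x_2\le\varepsilon^9\}$ is saturated. This improves (C2) and completes the proof. ∎

## 6. Proof of Theorem 2

Suppose, for a contradiction, that
$$\|\nabla\omega^s(t)\|_\infty\le e^M\qquad\text{for all }t\le N\text{ and }1\le|s|\le2. \tag{23}$$

### Step 1. There is a balanced parameter with $2<\nu<6$ on $[0,N]$

Work in the fixed frame. Velocities are $O(1/\varepsilon)$. So all the $\omega^s$ are supported in a disc of radius $CN/\varepsilon$, and they are $Ce^M/\varepsilon$-Lipschitz in $(t,x)$.

Choose an $e^{-6M}$-net $(t_i,x_i)$ of this space-time cylinder with at most $e^{19M}$ points. The map
$$\Phi(s)=\big(\omega^s(t_i,x_i)-\omega^{-s}(t_i,x_i)\big)_i$$
is continuous and odd. By (4), every point of its compact zero set $\mathcal Z$ is balanced.

Suppose that $\nu$ leaves $(2,6)$ by time $N$ for every $s\in\mathcal Z$. Split $\mathcal Z=\mathcal Z_-\cup\mathcal Z_+$ according to whether $\nu\le2$ or $\nu\ge6$ at the first such time.

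Both sets are relatively open. Indeed, let $s\in\mathcal Z_+$ exit at time $t_s$. A nearby $s'\in\mathcal Z$ has $\nu>2$ on $[0,t_s]$ and $\nu(t_s)>5$. If it has not yet exited, (8) shows that $\nu$ increases until it does. Hence $s'\in\mathcal Z_+$. The argument for $\mathcal Z_-$ is the same.

Since $\nu(0)=6|s|-5+o(1)$, the sets $\mathcal Z_-\cup\{|s|\le1\}$ and $\mathcal Z_+\cup\{|s|\ge2\}$ are closed and disjoint. Choose a continuous $k:\mathbb R^n\to\mathbb R$, equal to $-1$ on the first and $1$ on the second. Then
$$\mathcal O=\{s:\ k(s)+k(-s)<0\}$$
is a bounded symmetric open neighbourhood of $0$, with boundary in $\{1\le|s|\le2\}$.

Borsuk's theorem [De, §4] states that every continuous odd map from the boundary of such a set to $\mathbb R^m$, with $m<n$, has a zero. Apply it to
$$s\mapsto\big(\Phi(s),\ k(s)-k(-s)\big).$$
We obtain $s\in\mathcal Z$ with $k(s)=0$, a contradiction.

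Fix a balanced $s$ with $2<\nu<6$ on $[0,N]$. Proposition 6 applies to it.

### Step 2. Two particles with different vorticity are trapped

Consider the square $\{|y_1|,|y_2|\le r(t)\}$, which extends into both half-planes. Use (20) with $\ell=2r$, Proposition 6, and the definition of $r$. Relative to the moving boundary, the flow is strictly inward on the vertical sides and strictly outward on the horizontal sides.

On any vertical segment spanning the initial square, the points that exit through the top and those that exit through the bottom form disjoint, nonempty, open sets. Some point of the segment therefore stays in the square up to time $N$.

On the initial square, $\omega^s(0)=\beta_s$ depends only on $x_1$. Some coordinate of $s$ has $|s_i|\ge n^{-1/2}$. We can thus choose two trapped particles whose vorticities differ by at least $n^{-L-1}$. Let $\Delta(t)$ be the difference of their positions.

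### Step 3. They come too close

On $[N/2,N]$ we have $r=e^{-2M}$ and $S:=S(t,2r)\ge caN$. By (23) and the Schauder estimate, $[\nabla u]_{C^{3/4}}\le Ce^M$. So $\nabla u$ oscillates by at most $Ce^{-M/2}$ on the square. Comparing with (20), we find $\nabla u=\operatorname{diag}(-S,S)+O(1)$ there. Thus
$$\dot\Delta=\big(\operatorname{diag}(-S,S)+O(1)\big)\Delta .$$

The cone $|\Delta_2|\ge|\Delta_1|$ is forward invariant, and in it $\log|\Delta_2|$ grows at rate at least $S/2$. The same holds backward in time, with the indices exchanged. At time $3N/4$, the vector $\Delta$ lies in one of these two cones. Since $|\Delta|\le1$ on $[N/2,N]$,
$$|\Delta(3N/4)|\le e^{-caN^2}=e^{-cL^2M}.$$
By (23), $n^{-L-1}\le e^{M-cL^2M}$. But $\log n\le21M$, so this is false for large $L$.

Hence (23) fails, and Theorem 2 is proved. ∎

## 7. Proof of Theorem 1

Take $\varepsilon=2^{-j}$, with $j$ large, and rescale the solution from Theorem 2:
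$$\omega^{(j)}(t,x)=L^{-2}\varepsilon^2\,\omega\big(L^{-2}\varepsilon^2t,\ \varepsilon x\big).$$
Then $\|\omega^{(j)}_0\|_{W^{k,1}}=O_k(L^{-2})$. The size, support and zero integral of the unscaled vorticity give energy $O(L)$, so $\|u_0^{(j)}\|_{L^2}=O(L^{-3/2})$. Every seminorm of $u^{(j)}_0$ in $\mathcal X$ is therefore summable in $j$.

Moreover, at some time $t_j\le L^2\varepsilon^{-2}N\le2^{14j/3}$,
$$\log\|\nabla\omega^{(j)}(t_j)\|_\infty>\tfrac12M_j+1,\qquad M_j=2^{16j/3}(j\log2)^{-32}. \tag{24}$$

We use two standard facts.

1. For finite $T$, the solution map is continuous from $H^4$ to $C([0,T];H^4)$.
2. If $u^A$ and $u^B$ are solutions lying in every $H^m$, then the solution with datum $u_0^A+u_0^B(\cdot-\lambda e_1)$ differs from $u^A+u^B(\cdot-\lambda e_1)$ by a quantity tending to zero in $C([0,T];H^4)$ as $\lambda\to\infty$.

The second fact is proved in [CZ, §2]. The sum solves the equation up to an error tending to zero in $H^4$, and the usual energy estimate applies.

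Given $\bar u_0\in\mathcal X$ and a large $j_0$, set
$$u_0=\bar u_0+\sum_{j\ge j_0}u_0^{(j)}(\cdot-\lambda_je_1).$$
Choose the $\lambda_j$ inductively. By the second fact and (24), we can take $\lambda_j$ so large that:

- the solution issued from the $j$-th partial sum has $\log\|\nabla\omega(t_j)\|_\infty>\frac12M_j$;
- the corresponding strict inequalities at $t_{j_0},\dots,t_{j-1}$ remain valid.

The series converges in $\mathcal X$. By the first fact, the solution issued from $u_0$ satisfies $\log\|\nabla\omega(t_j)\|_\infty\ge\frac12M_j$ for all $j\ge j_0$.

If $2^{14j/3}\le T\le2^{14(j+1)/3}$, it follows that
$$\log\sup_{t\le T}\|\nabla\omega(t)\|_\infty\ge\tfrac12M_j\ge c\,T^{8/7}(\log T)^{-32}.$$
Since $u_0\to\bar u_0$ as $j_0\to\infty$, this proves (a).

For (b), let $\mathcal U_k$ be the set of data for which $\log\|\nabla\omega(t)\|_\infty>t^{8/7-1/k}$ at some time $t>k$. It is open by the first fact. It is dense by (a), since the gradient is bounded on bounded time intervals. The intersection of the $\mathcal U_k$ is the required residual set. The same argument applies in $H^m$ for $m\ge4$, because $\mathcal X$ is dense among divergence-free $H^m$ fields. ∎

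## References

[AS] T. Alazard, A. R. Said, *Generic small-scale creation in the two-dimensional Euler equation*, arXiv:2603.13079.

[BL] J. Bourgain, D. Li, *Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces*, Invent. Math. 201 (2015).

[CGV] S. Childress, A. Gilbert, P. Valiant, *Eroding dipoles and vorticity growth for Euler flows in $\mathbb R^3$: axisymmetric flow without swirl*, J. Fluid Mech. 805 (2016).

[CJ] K. Choi, I.-J. Jeong, *Infinite growth in vorticity gradient of compactly supported planar vorticity near Lamb dipole*, Nonlinear Anal. Real World Appl. 65 (2022).

[CZ] X. Chen, Z. Zhang, *Double exponential growth for the Euler equation on the whole plane*, arXiv:2611.11705.

[D] S. Denisov, *Infinite superlinear growth of the gradient for the two-dimensional Euler equation*, Discrete Contin. Dyn. Syst. 23 (2009).

[De] K. Deimling, *Nonlinear Functional Analysis*, Springer, 1985.

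[ISG] D. Iftimie, T. Sideris, P. Gamblin, *On the evolution of compactly supported planar vorticity*, Comm. Partial Differential Equations 24 (1999).

[JYZ] I.-J. Jeong, Y. Yao, T. Zhou, *Superlinear gradient growth for 2D Euler equation without boundary*, arXiv:2507.15739.

[KS] A. Kiselev, V. Šverák, *Small scale creation for solutions of the incompressible two-dimensional Euler equation*, Ann. of Math. 180 (2014).

[Me] D. Meyer, *Long time confinement of multiple concentrated vortices*, arXiv:2506.01477.

[X] X. Xu, *Fast growth of the vorticity gradient in symmetric smooth domains for 2D incompressible ideal flow*, arXiv:1411.1355.

[YY] X. Yan, Y. Yao, *Sharp stability for the interaction energy*, Arch. Ration. Mech. Anal. 246 (2022).

[Z1] A. Zlatoš, *Exponential growth of the vorticity gradient for the Euler equation on the torus*, Adv. Math. 268 (2015).

[Z2] A. Zlatoš, *Maximal double-exponential growth for the Euler equation on the half-plane*, arXiv:2507.04198.
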